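\documentclass[11pt,leqno]{article}
\usepackage{fullpage,amssymb,amsmath}
\title{Classification of algebraic monodromy groups of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\g{\mathfrak{g}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
We determine the connected algebraic monodromy group of an arbitrary polarized Lagrangian fibration over a quasi-projective base. It is a product of symplectic groups over $\Q$, each acting on a single copy of its standard representation. The proof attaches to the fibration a transitive $\Z$-graded Lie algebra, whose component of degree $0$ is the monodromy Lie algebra, and applies Cartan's classification of infinite Lie algebras. For a compact hyperk\"ahler manifold of dimension $2n$ three possibilities remain: the fibration is isotrivial, or the Zariski closure of the monodromy is $SL_2^n\rtimes S_n$, or it is the whole of $Sp_{2n}$.
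\end{abstract}

\section*{Introduction}

Let $X$ be a complex manifold of dimension $2n$ with a holomorphic symplectic form $\sigma$, and let $B$ be a smooth connected quasi-projective variety of dimension $n$. By a (smooth, polarized) {\em Lagrangian fibration} we mean a proper holomorphic submersion $f:X\to B$ with connected fibres $X_b$, such that $\sigma|_{X_b}=0$ for all $b$, and some section of $R^2f_*\Q$ is a K\"ahler class on every fibre. The fibres are then abelian varieties. Hitchin systems, Seiberg--Witten geometries and the Lagrangian fibrations of compact hyperk\"ahler manifolds all have this form once the singular fibres are removed.

Fix $o\in B$ and put $V=H^1(X_o,\C)$. This space is defined over $\Q$, and the polarization endows it with a rational symplectic form $Q$. The monodromy group $\Gamma$ is the image of $\pi_1(B,o)$ in $Sp(V)$. Its Zariski closure $G$ is the {\em algebraic monodromy group}. We denote by $G^\circ$ the identity component of $G$ and by $\g$ its complex Lie algebra. The fibration is {\em isotrivial} if $G$ is finite.

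Which groups $G$ occur? For arbitrary families of abelian varieties there is a long list, including unitary, orthogonal and spin groups over totally real fields. Donagi and Markman \cite{DM} found the local condition for a family to be Lagrangian: the derivative of the period map must be a symmetric cubic tensor. We determine the effect of this condition on the monodromy.

The question has been studied most for compact hyperk\"ahler manifolds. Oguiso \cite{O} showed that the generic fibre has Picard number one, and Voisin \cite{Vo} that the real variation of Hodge structure on $H^1$ of the fibres is irreducible. Matsushita conjectured that the fibration is either isotrivial or of maximal variation. This was proved under additional hypotheses by van Geemen and Voisin \cite{GV}, and in general by Bakker \cite{Ba}. The isotrivial case is studied in \cite{KLM}, and irreducibility over $\C$ in the other case is, as far as we know, due to Varvak \cite{Va}. These results do not determine $G$; for instance, they allow a family of abelian varieties with real multiplication which dominates a Hilbert modular variety. In the non-compact case the monodromy has been computed for particular systems, such as the Hitchin systems of $SL_n$ and $GL_n$ \cite{Bar}. In the physics literature, Mumford--Tate groups and rigidity of Seiberg--Witten geometries are discussed by Cecotti \cite{Ce}.

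We prove the following two theorems.

\begin{theorem}\label{th:0.1}
For every Lagrangian fibration $f:X\to B$ there is an orthogonal decomposition
$$V=V_0\oplus V_1\oplus\dots\oplus V_k,\qquad k\geq 0,$$
into subspaces defined over $\Q$, such that
$$G^\circ=Sp(V_1)\times\dots\times Sp(V_k),$$
where $Sp(V_i)$ acts in the standard way on $V_i$ and trivially on the other summands.
\end{theorem}

Every group of this form occurs (see Appendix A). The theorem implies that a very general fibre is isogenous to the product of a fixed abelian variety and of $k$ pairwise non-isogenous abelian varieties with endomorphism ring $\Z$. Thus the moving part of an algebraic integrable system never has real, complex or quaternionic multiplication.

Recall that a compact hyperk\"ahler manifold is a simply connected compact K\"ahler manifold whose space of holomorphic $2$-forms is spanned by a symplectic form.

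\begin{theorem}\label{th:0.2}
Let $M$ be a compact hyperk\"ahler manifold of dimension $2n$, and let $\bar f:M\to P$ be a surjective holomorphic map with connected fibres onto a normal projective variety with $0<\dim P<2n$. Let $G$ be the algebraic monodromy group of the smooth part of $\bar f$. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $G$ is finite;
\item[(ii)] $n\geq2$, and $G=SL_2^n\rtimes S_n$ is the stabilizer in $Sp(V)$ of an unordered orthogonal decomposition of $V$ into $n$ rational planes;
\item[(iii)] $G=Sp(V)$.
\end{itemize}
\end{theorem}

In case (ii) the smooth fibres are isogenous to products of elliptic curves, as happens for the Hilbert scheme of an elliptic K3 surface. In cases (ii) and (iii) the Hodge conjecture follows for all powers of a very general fibre.

The method comes from the classification of simple $n$-Lie superalgebras by Cantarini and Kac \cite{CK}. They view a commutative product on a space $V$ as an element of the universal $\Z$-graded Lie (super)algebra $W(V)$, form the transitive subalgebra that it generates with $V$, and identify this subalgebra in the list of simple linearly compact ones. In our case the Donagi--Markman cubic at a point $b$ defines a commutative product $\mu_b$ on $V$. This product is nilpotent and says little by itself, but its multiplication operators lie in $\g$. We obtain a graded subalgebra $\Lie f=\prod_{j\geq-1}\Lie_jf$ of $W(V)$ with the following properties:
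\begin{list}{}{}
\item (L1)\quad $\Lie_{-1}f=V$;
\item (L2)\quad $\Lie_0f$ is a semisimple subalgebra of $sp(V)$, namely $\g$;
\item (L3)\quad $\mu_b\in\Lie_1f$ for all $b$.
\end{list}
By Cartan's classification, the component of degree 1 of such an algebra is supported on subspaces $U\subset V$ with $sp(U)\subset\g$. This gives Theorem \ref{th:0.1} over $\R$.

For example, suppose that the fibres are isogenous to squares of abelian varieties, in such a way that $V=U\oplus U'$ with $\g$ acting diagonally. Then $\mu_b(U,U')\subset U\cap U'=0$. So multiplication by an element of $U$ is an element of $\g$ which vanishes on $U'$, and is therefore zero. The same holds for $U'$, hence $\mu_b=0$ and the fibration is isotrivial.

Two further arguments are needed. The rationality of the $V_i$ is proved in Section \ref{sec:4} by comparing a product decomposition of the period image with the finiteness of its volume. Theorem \ref{th:0.2} follows in Section \ref{sec:5} from a bound on the local monodromy around the discriminant.

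\section{Preliminaries on graded Lie algebras and monodromy}\label{sec:1}

Let $U$ be a finite-dimensional complex vector space. The universal Lie algebra
$$W(U)=\prod_{j\geq-1}W_j(U),\qquad W_j(U)=\Hom(S^{j+1}U,U),$$
is the Lie algebra of formal vector fields on $U$. We have $W_{-1}(U)=U$ and $W_0(U)=gl(U)$, and $W_1(U)$ is the space of commutative products on $U$. The bracket is normalized as in \cite{CK}, so that
$$[\phi,u](u_1,\dots,u_j)=\phi(u,u_1,\dots,u_j),\qquad \phi\in W_j(U),\ u\in U.$$
In particular $W(U)$ is {\em transitive}: no non-zero element of degree $j\geq0$ commutes with $U$.

For a subalgebra $\fa\subset gl(U)$, the $j$-th prolongation $\fa^{(j)}$ consists of the $\phi\in W_j(U)$ with $\phi(u_1,\dots,u_j,\cdot)\in\fa$ for all $u_1,\dots,u_j$. The full prolongation $\Pr(\fa)=U\oplus\fa\oplus\prod_{j\geq1}\fa^{(j)}$ is a subalgebra of $W(U)$. We use the following form of Cartan's classification.

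\begin{theorem}[\cite{Ca}, \cite{KN}, \cite{GQS}]\label{th:Cartan}
If $\fa\subset gl(U)$ acts irreducibly and $\Pr(\fa)$ is infinite-dimensional, then $\fa$ is $gl(U)$, $sl(U)$, $sp(U)$ or $sp(U)\oplus\C1$, in the last two cases for some symplectic form on $U$.
\end{theorem}

The next lemma is a well known consequence (cf.\ \cite{KN}).

\begin{lemma}\label{lem:1.2}
If $\fa\subset sl(U)$ acts irreducibly and $\fa^{(1)}\neq0$, then $\fa=sl(U)$, or $\fa=sp(U)$ for some symplectic form on $U$.
\end{lemma}
{\bf Proof.} By Theorem \ref{th:Cartan} it suffices to show that $\Pr(\fa)$ is infinite-dimensional. Suppose that it is not, and let $I$ be a non-zero ideal of it. By transitivity, repeated brackets with $U$ give $I\cap U\neq0$, hence $U\subset I$ by irreducibility. Then $I$ contains $[\fa^{(1)},U]$, a non-zero subspace of $\fa$, which does not commute with $U$. So $\Pr(\fa)$ has no non-zero abelian ideals and is semisimple. Its grading derivation is therefore inner, say $\mathrm{ad}\,h$. Since $[h,h]=0$, we have $h\in\fa$. But $h$ acts on $U$ as $-1$, which contradicts $\fa\subset sl(U)$. \hfill$\Box$

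\medskip
Now let $f:X\to B$ be a Lagrangian fibration and let $\tilde B$ be the universal cover of $B$. For $b\in\tilde B$, parallel transport identifies the first cohomology of the fibre at $b$ with $V$, and gives a Hodge decomposition $V=V^{1,0}_b\oplus V^{0,1}_b$. The subspace $V^{1,0}_b$ is Lagrangian and depends holomorphically on $b$. The Hermitian form $iQ(v,\bar v)$ is positive definite on $V_b^{1,0}$ and negative definite on $V_b^{0,1}$. For $z\in\C^\times$ let $h_b(z)\in Sp(V)$ act as $z$ on $V_b^{1,0}$ and as $z^{-1}$ on $V_b^{0,1}$. For $\xi\in T_b\tilde B$ the {\em Higgs operator} $\theta_\xi\in sp(V)$ is defined by
\begin{equation}\label{eq:1.1}
\theta_\xi(V_b^{0,1})=0,\qquad \theta_\xi(v(b))=(\partial_\xi v)^{0,1},
\end{equation}
where $v$ is any local holomorphic section of $V^{1,0}$.

Pulling $f$ back to a connected finite \'etale cover of $B$ gives another Lagrangian fibration with the same group $G^\circ$. The following facts hold for any polarized integral variation of Hodge structure over $B$.

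\begin{theorem}\label{th:Hodge}
\begin{itemize}
\item[(a)] The group $G^\circ$ is semisimple {\rm(\cite[4.2.9]{D1}, \cite{A})}.
\item[(b)] If $t\in V^{\otimes r}$ is invariant under a subgroup of finite index in $\Gamma$, then the Hodge components of $t$ at $b\in\tilde B$ do not depend on $b$ {\rm(the theorem of the fixed part, \cite[7.22]{S})}.
\item[(c)] For $b$ outside a countable union of proper analytic subsets, every rational Hodge class in $V^{\otimes r}$ at $b$ is $G^\circ$-invariant {\rm(\cite[7.5]{D2}, \cite{A})}.
\end{itemize}
\end{theorem}

Points as in (c) are called very general. The following standard consequence is the link between the monodromy and the derivative of the period map.

\begin{lemma}\label{lem:1.4}
For all $b\in\tilde B$ and $\xi\in T_b\tilde B$, we have $\theta_\xi\in\g$, and $h_b(\C^\times)$ normalizes $\g$.
\end{lemma}
{\bf Proof.} Passing to a finite cover, we may assume $G=G^\circ$. A reductive subgroup of $Sp(V)$ is the pointwise stabilizer of its invariants in the spaces $V^{\otimes r}$ \cite[3.1]{D3}. Let $t$ be such an invariant. By Theorem \ref{th:Hodge}(b), its components $t^{p,q}$ are constant on $\tilde B$, hence $\Gamma$-invariant. So $h_b(\C^\times)$ preserves each space of invariants, and normalizes $G$. Next, $\theta_\xi t^{p,q}$ is the component of type $(p-1,q+1)$ of $\partial_\xi t^{p,q}=0$. So $\theta_\xi$ annihilates all invariants, and lies in $\g$. \hfill$\Box$

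\section{The main construction}\label{sec:2}

Let $\xi\in T_b\tilde B$. Choose local lifts $\tilde\xi$ of $\xi$ along the fibre $X_b$. As the fibre is Lagrangian, the holomorphic $1$-form
$$\alpha(\xi)=(\iota_{\tilde\xi}\sigma)|_{X_b}$$
does not depend on the lifts, and $\alpha:T_b\tilde B\to V_b^{1,0}$ is an isomorphism. Thus $\alpha$ is a $V$-valued $(1,0)$-form on $\tilde B$, equivariant under $\pi_1(B,o)$. The next lemma is the cubic condition of \cite{DM}; see also \cite{F}.

\begin{lemma}\label{lem:2.1}
There is a holomorphic map $a:\tilde B\to V$ with $da=\alpha$. For $\xi,\eta\in T_b\tilde B$ one has $\theta_\xi\alpha(\eta)=\theta_\eta\alpha(\xi)$.
\end{lemma}
{\bf Proof.} Trivialize $f$ smoothly over a small ball. The pairing of $\alpha$ with a $1$-cycle $\gamma$ of the fibre is, up to sign, the fibre integral of $\sigma$ over $\gamma$. It is closed because $\sigma$ is closed. So $\alpha$ is a closed $(1,0)$-form, and has a holomorphic primitive $a$. Extend $\xi,\eta$ to commuting holomorphic vector fields. By (\ref{eq:1.1}) we have $\theta_\xi\alpha(\eta)=(\partial_\xi\partial_\eta a)^{0,1}$, which is symmetric in $\xi$ and $\eta$. \hfill$\Box$

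\medskip
For $b\in\tilde B$ we define a product on $V$ by
\begin{equation}\label{eq:2.1}
\mu_b(u,v)=\theta_\xi(v),\qquad\mbox{where }\ \alpha(\xi)=u^{1,0}.
\end{equation}
It depends only on $u^{1,0}$ and $v^{1,0}$, and is commutative by Lemma \ref{lem:2.1}. Hence $\mu_b\in W_1(V)$.

\begin{definition}\label{def:2.2}
A closed graded subalgebra $L=\prod_{j\geq-1}L_j$ of $W(V)$ is {\em admissible} if $L_{-1}=V$ and $L_0$ is a semisimple subalgebra of $sp(V)$. We denote by $\Lie f$ the closed graded subalgebra of $W(V)$ generated by $V$, $\g$ and all the $\mu_b$, $b\in\tilde B$.
\end{definition}

\begin{lemma}\label{lem:2.3}
The Lie algebra $\Lie f$ is admissible, and $\Lie_0f=\g$.
\end{lemma}
{\bf Proof.} By (\ref{eq:2.1}) and Lemma \ref{lem:1.4}, $\mu_b\in\g^{(1)}$. Hence $\Lie f\subset\Pr(\g)$, so that $\Lie_0f=\g$. This algebra is semisimple by Theorem \ref{th:Hodge}(a). \hfill$\Box$

\section{The structure of admissible Lie algebras}\label{sec:3}

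Let $L$ be admissible. We call a non-zero $L_0$-submodule $U\subset V$ a {\em block} if $Q|_U$ is non-degenerate and $L_0\supset sp(U)$. Here $sp(U)$ is understood to act by zero on $U^\perp$.

If $U$ is a block, then $sp(U)$ is a simple ideal of $L_0$ and $U=sp(U)V$. Distinct blocks $U,U'$ therefore give commuting ideals. By Schur's lemma $sp(U')$ acts on $U$ by scalars, hence by zero, so that $U\perp U'$. Thus there are finitely many blocks $V_1,\dots,V_k$, and we have an orthogonal decomposition into submodules
\begin{equation}\label{eq:3.1}
V=V_0\oplus V_1\oplus\dots\oplus V_k,\qquad V_0=(V_1\oplus\dots\oplus V_k)^\perp.
\end{equation}

\begin{theorem}\label{th:3.1}
If $L$ is admissible, then $\mu(V_0,V)=0$ for every $\mu\in L_1$.
\end{theorem}
{\bf Proof.} Refine (\ref{eq:3.1}) to a decomposition into irreducible $L_0$-modules. Let $U\subset V_0$ be one of the summands, and let $U'$ be the sum of all the others. The multiplication operators $\mu(v,\cdot)=[\mu,v]$ lie in $L_0$, so they preserve $U$ and $U'$. By commutativity,
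\begin{equation}\label{eq:3.2}
\mu(U,U')\subset U\cap U'=0.
\end{equation}
It remains to show that $\mu(U,U)=0$.

Suppose not, and let $\fa$ be the image of $L_0$ in $gl(U)$. It is semisimple and irreducible, and the restriction of $\mu$ to $U$ is a non-zero element of $\fa^{(1)}$. By Lemma \ref{lem:1.2}, $\fa$ is the special linear algebra or a symplectic algebra of $U$. In particular it is simple.

Let $\fb$ be the ideal of $L_0$ consisting of the elements which vanish on $U'$. By (\ref{eq:3.2}) it contains the operators $\mu(u,\cdot)$, $u\in U$, so $\fb\neq0$. Restriction to $U$ embeds $\fb$ as an ideal in $\fa$, hence $\fb\simeq\fa$ and $U=\fb V$. Since $\fb$ preserves $Q$ and annihilates $U'$, we get $Q(U,U')=0$. So $Q|_U$ is non-degenerate and $\fb\subset sp(U)$. Comparing dimensions, we find $\fb=sp(U)$. Thus $U$ is a block, which is impossible since $U\subset V_0$. \hfill$\Box$

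\medskip
From now on (\ref{eq:3.1}) denotes the decomposition associated to $L=\Lie f$, and $\dim V_i=2m_i$. Since $\Gamma$ normalizes $\g$, it permutes the blocks and preserves $V_0$. Since $\g$ and $Q$ are defined over $\Q$, the same is true of $\Aut\C$. In particular $V_0$ is defined over $\Q$.

\begin{corollary}\label{cor:3.2}
\begin{itemize}
\item[(a)] Each $V_i$ is defined over $\R$ and is a Hodge substructure of $V$ at every $b\in\tilde B$.
\item[(b)] The Hodge structure on $V_0$ does not depend on $b$, and $G^\circ=Sp(V_1)\times\dots\times Sp(V_k)$.
\item[(c)] Near any point, $\tilde B$ is a product of polydiscs of dimensions $m_0,\dots,m_k$, in such a way that $(V_i)_b^{1,0}$ depends only on the $i$-th component of $b$.
\end{itemize}
\end{corollary}
{\bf Proof.} (a) By Lemma \ref{lem:1.4}, the connected group $h_b(\C^\times)$ permutes the blocks, so it preserves each $V_i$. Therefore $V_i$ is the sum of its intersections with $V_b^{1,0}$ and $V_b^{0,1}$. For a non-zero vector $v$ in one of these intersections, $Q(v,\bar v)\neq0$. So if $V_i$ is a block, then the block $\overline{V_i}$ is not orthogonal to $V_i$, and must be equal to it.

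(b) By Theorem \ref{th:3.1} and (\ref{eq:2.1}), all Higgs operators vanish on $V_0$. So $(V_0)_b^{1,0}$ is constant on $\tilde B$, and hence $\Gamma$-invariant. Then $\Gamma$ preserves both a lattice and the positive definite Hodge metric on $V_0$, so it acts on $V_0$ through a finite group. Thus $\g$ annihilates $V_0$. It also preserves each block $V_i$ and contains each $sp(V_i)$, which proves (b).

(c) Let $a_i:\tilde B\to V_i$ be the components of the map $a$ of Lemma \ref{lem:2.1}. The image of $da_i$ at $b$ is $(V_i)_b^{1,0}$, so $a_i$ has constant rank $m_i$. Locally, $a_i$ is the composite of a submersion $z_i$ to $\C^{m_i}$ and an embedding. Since $a$ is an immersion and $\sum m_i=n$, the map $(z_0,\dots,z_k)$ is a coordinate system. Finally, $(V_i)_b^{1,0}$ is the tangent space of the $i$-th embedding at $z_i(b)$. \hfill$\Box$

\section{Proof of Theorem \ref{th:0.1}}\label{sec:4}

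By Corollary \ref{cor:3.2}(b), it remains to show that every block is defined over $\Q$. Throughout this section we assume the contrary. Renumbering the blocks, we may suppose that $V_1,\dots,V_d$ form an orbit of $\Aut\C$, with $d\geq2$. Let $2m$ be their common dimension.

The subspace $V'=V_1\oplus\dots\oplus V_d$ and the group $H=Sp(V_1)\times\dots\times Sp(V_d)$ are defined over $\Q$. We have $H(\R)=H_1\times\dots\times H_d$ with $H_i\simeq Sp_{2m}(\R)$. A rational element which is trivial on one block is trivial on its conjugates. Hence
\begin{equation}\label{eq:4.1}
\mbox{each projection } H(\Q)\to H_i \mbox{ is injective.}
\end{equation}
Let $D_i$ be the Siegel space of positive Lagrangian subspaces of $V_i$. Put $D=D_1\times\dots\times D_d$, with the product of the invariant K\"ahler metrics. We have the period map
$$\varphi=(\varphi_1,\dots,\varphi_d):\tilde B\to D,\qquad\varphi_i(b)=(V_i)_b^{1,0}.$$

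Let $\Lambda\subset H(\Q)$ be the principal congruence subgroup of level 3 with respect to the lattice $V'\cap H^1(X_o,\Z)$. It is torsion-free. Passing to a finite \'etale cover of $B$, we may assume that $\Gamma\subset G^\circ$ and that $\Gamma$ acts on $V'$ through $\Lambda$. The quotient $S=\Lambda\backslash D$ is a smooth quasi-projective variety \cite{BB}, and the induced map $\Phi:B\to S$ is algebraic \cite{Bo}.

Let $Z$ be the Zariski closure of $\Phi(B)$. Let $\tilde Z$ be the irreducible component of its preimage in $D$ which contains $\varphi(\tilde B)$, and let $\Delta$ be the stabilizer of $\tilde Z$ in $\Lambda$. The group $\Delta$ contains the monodromy group of $V'$. Hence its projection $\Delta_i$ to $H_i$ is Zariski dense.

\begin{lemma}\label{lem:4.1}
\begin{itemize}
\item[(a)] $\tilde Z=Z_1\times\dots\times Z_d$, where $Z_i\subset D_i$ is a closed irreducible analytic subset of dimension at most $m$.
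\item[(b)] The quotient $\Delta\backslash\tilde Z$ has finite volume.
\end{itemize}
\end{lemma}
{\bf Proof.} (a) Choose a point of $\tilde B$ at which every $\varphi_i$ has maximal rank, and whose image in $Z$ is a smooth point. By Corollary \ref{cor:3.2}(c), $\varphi$ maps a suitable neighbourhood of it onto a product $Y_1\times\dots\times Y_d$ of submanifolds $Y_i\subset D_i$ of dimension at most $m$. The dimension of this product is the generic rank of $\Phi$, which is $\dim Z$. So the product is open in $\tilde Z$.

Consider the holomorphic map
$$\tilde Z\times\dots\times\tilde Z\to D,\qquad(y^1,\dots,y^d)\mapsto(y^1_1,\dots,y^d_d).$$
It sends a non-empty open subset of its source into $\tilde Z$. The source is irreducible, so the whole image lies in $\tilde Z$. Thus $\tilde Z$ is the product of its projections $Z_i$. Each $Z_i$ is identified with a slice of $\tilde Z$, so it is closed and analytic. It is irreducible, of dimension $\dim Y_i$.

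(b) Only one component of the preimage of $Z$ passes through a point lying over the smooth locus $Z_{\rm reg}$. Hence $\Delta\backslash\tilde Z\to Z$ is injective over $Z_{\rm reg}$, and it suffices to show that $Z_{\rm reg}$ has finite volume. This is standard. Compactify $Z_{\rm reg}$ by a normal crossing divisor. Near the boundary it is a product of discs and punctured discs. By the Schwarz lemma, the metric induced from $S$ is there bounded by a multiple of the Poincar\'e metric, whose volume near the boundary is finite. \hfill$\Box$

\begin{lemma}\label{lem:4.2}
We have $m=1$, the map $\Phi$ is dominant, and the projection of $\Lambda$ is dense in $H_1\simeq SL_2(\R)$ for the usual topology.
\end{lemma}
{\bf Proof.} The group $\Delta_i$ acts irreducibly on $V_i$, so it has no fixed point in $D_i$. Therefore $\Delta_i$ is unbounded in $H_i$ and $\dim Z_i>0$. Since $H_i$ acts properly on $D_i$, a relatively compact open subset of $Z_i$ has infinitely many pairwise disjoint $\Delta_i$-translates. So every $Z_i$ has infinite volume.

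Suppose that $\Delta_1$ is discrete. By (\ref{eq:4.1}) it is isomorphic to the torsion-free group $\Delta$. Thus $\Delta$ acts freely and properly discontinuously on $D_1$. Choose a non-empty open subset $O\subset Z_1$ which is disjoint from its translates by all non-trivial elements of $\Delta$. Then $O\times Z_2\times\dots\times Z_d$ embeds in $\Delta\backslash\tilde Z$. Its volume is infinite because $d\geq2$, contrary to Lemma \ref{lem:4.1}(b). In the same way, no $\Delta_i$ is discrete.

The Lie algebra of the closure of $\Delta_i$ in the usual topology is therefore non-zero. It is normalized by the Zariski dense group $\Delta_i$, so it is an ideal of the simple algebra $sp_{2m}(\R)$. Hence $\Delta_i$ is dense in $H_i$. As $Z_i$ is closed and $\Delta_i$-invariant, $Z_i=D_i$. Now Lemma \ref{lem:4.1}(a) gives $m(m+1)/2\leq m$, that is, $m=1$. Finally $\tilde Z=D$, so $Z=S$. \hfill$\Box$

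\medskip
Thus $S$ is a Hilbert modular variety. To exclude this case we use the norm of the product $\mu_b$ on the first block. Choose a real symplectic basis $e,e'$ of $V_1$, identifying $D_1$ with the upper half-plane in such a way that $(V_1)_b^{1,0}=\C(e+\tau e')$, where $\tau=\varphi_1(b)$. The $V_1$-component of $\alpha$ is
$$da_1=(e+\tau e')\,dz,$$
where $z$ is the coefficient of $e$ in $a_1$. The form $dz$ vanishes nowhere. Since $\tau\,dz$ is closed, $\tau$ is locally a holomorphic function of $z$. Put
\begin{equation}\label{eq:4.2}
s=\frac{|d\tau/dz|^2}{(\im\tau)^3}.
\end{equation}
A deck transformation acts on $\tau$ by a real M\"obius transformation, with some factor of automorphy $j$. By the equivariance of $\alpha$, it multiplies $dz$, $d\tau$ and $\im\tau$ by $j$, $j^{-2}$ and $|j|^{-2}$ respectively. Hence $s$ is a real-analytic function on $B$. It is not identically zero, because $\tau$ is not constant.

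\begin{lemma}\label{lem:4.3}
The function $s$ is constant.
\end{lemma}
{\bf Proof.} By generic smoothness and \cite[5.1]{Ve}, there is a non-empty Zariski open subset $S'\subset S$ such that $B'=\Phi^{-1}(S')\to S'$ is a submersion and a locally trivial topological fibration. Its fibres have a fixed finite number $r$ of connected components. On $B'$ we have $d\tau\neq0$, so $s$ is locally a function of $\tau$. In particular $s$ is constant on each component of a fibre.

Let $p$ be an elementary symmetric polynomial in the $r$ values so obtained. It is a function on $S'$, which we lift to the preimage $D'\subset D$ of $S'$. Using local sections of $\Phi$ through the $r$ components, we see that $p$ is continuous, and that locally on $D'$ it depends only on the first coordinate $\tau$. Each set $D'\cap(\{\tau\}\times D_2\times\dots\times D_d)$ is connected or empty, being the complement of an analytic subset in a connected manifold. So $p$ descends to a continuous function on the projection of $D'$ to $D_1$. This function is invariant under the projection of $\Lambda$, whose orbits in $D_1$ are dense by Lemma \ref{lem:4.2}. Hence $p$ is constant.

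It follows that $s$ takes finitely many values on the connected dense subset $B'$ of $B$. So $s$ is constant. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{th:0.1}.} By Lemma \ref{lem:4.3}, $s$ is a positive constant. Then (\ref{eq:4.2}) gives
$$3\log\im\tau=\log|d\tau/dz|^2-\log s.$$
The right-hand side is locally a harmonic function of $z$, hence of $\tau$. But $\log\im\tau$ is not harmonic on any open subset of the upper half-plane. This contradiction shows that all blocks are defined over $\Q$. \hfill$\Box$

\section{Monodromy groups of hyperk\"ahler manifolds, and very general fibres}\label{sec:5}

Let $\bar f:M\to P$ be as in Theorem \ref{th:0.2}. Let $B$ be the set of smooth points of $P$ over which $\bar f$ is a submersion, and put $X=\bar f^{-1}(B)$. We use the following known facts.
\begin{list}{}{}
\item (M1)\quad $\dim P=n$, every fibre of $\bar f$ has pure dimension $n$, and the fibres over $B$ are Lagrangian (\cite{M1}, \cite{M2}; see \cite{HM}).
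\item (M2)\quad The space of $\Gamma$-invariants in $H^2(X_o,\Q)$ is one-dimensional and is spanned by a K\"ahler class.
\end{list}
Statement (M2) combines the fact that $H^2(M,\Q)\to H^2(X_o,\Q)$ has rank one with Deligne's global invariant cycle theorem; see \cite{HM}, \cite{Vo}, \cite{Ba}. In particular, $f:X\to B$ is a Lagrangian fibration in our sense.

The next lemma is in line with the description of general singular fibres by Matsushita and by Hwang and Oguiso \cite{HO}. We give a direct proof, which allows multiple fibres.

\begin{lemma}\label{lem:5.1}
Let $E$ be an irreducible divisor of $M$ contained in $M\setminus X$. Then $C=\bar f(E)$ is a divisor in $P$, and the monodromy $T$ along a small loop around a general point of $C$ satisfies $\rank(T-1)\leq2$.
\end{lemma}
{\bf Proof.} The first claim follows from (M1). Choose a sequence of blow-ups $M'\to M$, with smooth centres outside $X$, such that $M'\setminus X$ is a divisor with simple normal crossings. The manifold $M'$ is K\"ahler. Let $g:M'\to P$ be the induced map. We keep the notation $\sigma$ for the pull-back of $\sigma$.

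Let $c$ be a general point of $C$. As $P$ is normal, it is smooth at $c$, and there are coordinates $t_1,\dots,t_n$ at $c$ in which $P\setminus B=\{t_n=0\}$. Let $Y$ be the reduced fibre $g^{-1}(c)$. By generic smoothness, applied to the intersections of the components of $M'\setminus X$, every point of $Y$ has local coordinates $t_1,\dots,t_{n-1},y_1,\dots,y_{n+1}$ in which
\begin{equation}\label{eq:5.1}
g=(t_1,\dots,t_{n-1},\,y_1^{e_1}\cdots y_r^{e_r}),\qquad e_j>0.
\end{equation}
So the components of $Y$ are compact K\"ahler manifolds of dimension $n$, meeting transversally.

Let $\xi$ be a constant linear combination of $\partial/\partial t_1,\dots,\partial/\partial t_{n-1}$. By (\ref{eq:5.1}) and a partition of unity, $\xi$ lifts to a smooth vector field $\tilde\xi$ of type $(1,0)$ near $Y$. We choose the lift linearly in $\xi$, and put $\eta=\iota_{\tilde\xi}\sigma$. On a smooth fibre, $\eta$ restricts to the holomorphic, hence closed, form $\alpha(\xi)$. Thus both $\sigma$ and $d\eta$ vanish on the smooth fibres. By (\ref{eq:5.1}), the tangent space of $Y$ at a general point of any component is a limit of tangent spaces of smooth fibres. So $\sigma$ and $d\eta$ vanish on every component of $Y$.

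Integrating $\eta$ along radial segments in the coordinates (\ref{eq:5.1}), we get local primitives on the components of $Y$ which agree on their intersections. They define a class $[\eta]\in H^1(Y,\C)$. Its restriction to a component is the class of the restriction of $\eta$, which is closed and of type $(1,0)$, hence holomorphic.

Let $Y_1$ be a component of $Y$ lying on the strict transform of $E$. Since $c$ is general, $M'\to M$ is an isomorphism near a general point $y\in Y_1$. So $\sigma$ is non-degenerate at $y$, and $T_yY_1$ is Lagrangian. If $\xi\neq0$, then $\tilde\xi(y)\notin T_yY_1$, and therefore $\eta|_{Y_1}\neq0$. Hence the image of $H^1(Y,\C)\to H^1(Y_1,\C)$ contains an $(n-1)$-dimensional subspace of $H^{1,0}(Y_1)$. This image is stable under complex conjugation, so
\begin{equation}\label{eq:5.2}
\dim H^1(Y,\C)\geq2n-2.
\end{equation}

Let $O$ be a small polydisc centred at $c$, and put $O^*=O\cap B$, $N=g^{-1}(O)$ and $N^*=g^{-1}(O^*)$. Since $g$ is proper, $H^1(N,\C)\to H^1(Y,\C)$ is surjective when $O$ is small enough. The restriction $H^1(N,\C)\to H^1(N^*,\C)$ is injective. The Leray spectral sequence gives an exact sequence
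$$0\to H^1(O^*,\C)\to H^1(N^*,\C)\to\ker(T-1).$$
A non-zero class coming from $H^1(O^*,\C)$ does not extend to $N$, because it is non-zero on a small loop around a component of $N\setminus N^*$. So $H^1(N,\C)$ embeds in $\ker(T-1)$, and the lemma follows from (\ref{eq:5.2}). \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{th:0.2}.} Apply Theorem \ref{th:0.1} to $f:X\to B$. If $k=0$, we are in case (i). Let $k\geq1$. A decomposition of $V$ into two non-zero orthogonal $\Gamma$-invariant subspaces would give two independent invariants in $H^2(X_o,\C)=\Lambda^2V$, contrary to (M2). Hence $V_0=0$, and $\Gamma$ permutes the blocks transitively. Let $2m$ be their common dimension. If $k=1$, we are in case (iii).

Let $k\geq2$. Since $M$ is simply connected, $\pi_1(X)$ is generated by the conjugates of small loops around the divisors $E\subset M\setminus X$. The map $\pi_1(X)\to\pi_1(B)$ is surjective, and it sends such a loop to a power of a small loop around $\bar f(E)$. By Lemma \ref{lem:5.1}, $\Gamma$ is therefore generated by elements $T$ with $\rank(T-1)\leq2$.

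Suppose that such a $T$ permutes the blocks in cycles of lengths $l_1,l_2,\dots$. A $T$-fixed vector in the sum of the blocks of one cycle is determined by its component in one of them. Hence
$$2\geq\rank(T-1)\geq2m\sum_j(l_j-1).$$
So either $T$ fixes every block, or $m=1$ and $T$ induces a transposition. The second possibility must occur, by transitivity. Thus $m=1$ and $k=n$. A transitive subgroup of $S_n$ generated by transpositions is $S_n$ itself. Since $G^\circ=SL_2^n$, the group $G$ is the full stabilizer in $Sp(V)$ of the set of blocks, and we are in case (ii). \hfill$\Box$

\medskip
We now return to an arbitrary Lagrangian fibration.

\begin{corollary}\label{cor:5.2}
Let $f:X\to B$ be a Lagrangian fibration and let $b$ be very general.
\begin{itemize}
\item[(a)] The fibre $X_b$ is isogenous to $A_0\times A_1\times\dots\times A_k$, where $\dim A_i=m_i$, the factor $A_0$ does not depend on $b$, $\End A_i=\Z$ for $i\geq1$, and $\Hom(A_i,A_j)=0$ for $i\neq j$.
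\item[(b)] If $V_0=0$, then the Hodge classes on every power of $X_b$ are generated by divisor classes. In particular the Hodge conjecture holds for these powers. This applies to every non-isotrivial fibration in Theorem \ref{th:0.2}.
\end{itemize}
\end{corollary}
{\bf Proof.} By Theorem \ref{th:0.1} and Corollary \ref{cor:3.2}, the $V_i$ are rational Hodge substructures, and the one on $V_0$ is constant. This gives the factors $A_i$. By Theorem \ref{th:Hodge}(c), every endomorphism of the rational Hodge structure $V$ commutes with $G^\circ$. So it preserves each $V_i$ and acts on each block by a scalar, which proves (a).

For the same reason, the Hodge classes on $X_b^r$ are $G^\circ$-invariant elements of $\Lambda(V^{\oplus r})$. If $V_0=0$, the first fundamental theorem for symplectic groups shows that these invariants are generated by the elements of degree 2 formed from the $Q|_{V_i}$. The latter are rational of type $(1,1)$, which proves (b). \hfill$\Box$

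\begin{remark}\em
If $V_0=0$, then $sp(V)$ has no non-zero $G^\circ$-invariant element. The first order deformations of a polarized family of abelian varieties over a fixed base are given by the invariant elements of $sp(V)$ of Hodge type $(-1,1)$ (see \cite{Fa} for curves and \cite{P} in general). Hence the family underlying a Lagrangian fibration without isotrivial factor is rigid, and it stays rigid on every finite \'etale cover of $B$.
\end{remark}

\section*{Appendix A}

The following standard examples show that the lists in Theorems \ref{th:0.1} and \ref{th:0.2} cannot be shortened.

\medskip\noindent{\bf Example 1.}\quad Let $K$ be a general polarized K3 surface of genus $n\geq2$. The Beauville--Mukai system, that is, the compactified Jacobian of the polarizing linear system, is a compact hyperk\"ahler manifold fibred over $\mathbb P^n$. Its monodromy is generated by Picard--Lefschetz transvections, so $G$ is connected and non-trivial. Thus $G=Sp_{2n}$. For $n=1$ one takes a non-isotrivial elliptic K3 surface.

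\medskip\noindent{\bf Example 2.}\quad Let $K\to\mathbb P^1$ be an elliptic K3 surface. The Hilbert scheme $K^{[n]}$, $n\geq2$, is fibred over $\mathbb P^n$, and its general fibre is a product of $n$ fibres of $K$. This gives case (i) of Theorem \ref{th:0.2} if $K$ is isotrivial, and case (ii) otherwise.

\medskip\noindent{\bf Example 3.}\quad For an abelian variety $A_0$, the projection $T^*A_0\to H^0(A_0,\Omega^1)$ is a Lagrangian fibration with trivial monodromy. Its products with the smooth parts of the fibrations in Example 1 realize all the groups and representations in Theorem \ref{th:0.1}.

\medskip\noindent{\bf Example 4.}\quad The $k$-th symmetric power of a fibration from Example 1, with fibres of dimension $m$, has $G=Sp_{2m}^k\rtimes S_k$. For $k\geq2$ its total space is singular. Taking $m\geq2$, we see that Theorem \ref{th:0.2} does not extend to singular symplectic varieties.

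\bigskip
Our results concern the Zariski closure of $\Gamma$. We do not know whether, in case (iii) of Theorem \ref{th:0.2}, the group $\Gamma$ is always arithmetic. Nor do we know whether case (ii) forces $M$ to be deformation equivalent to the Hilbert scheme of a K3 surface.

\end{document}
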